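\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\nn}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Heat-bath dynamics, gradient flows and the Green--Kubo mobility of random interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by Spohn's prediction for the motion of a reversible stochastic interface, we study the heat-bath dynamics of the $\nabla\phi$ model with a uniformly convex potential in any dimension $d\ge2$, the even and odd sites being updated in turn. We show that the diffusively rescaled height converges to the solution of $\partial_th=m(\nabla h)\dv D\sigma(\nabla h)$, where $\sigma$ is the surface tension and the mobility $m$ is given by the Green--Kubo variational formula. Previous derivations of this law for $d\ge 2$ relied on the gradient condition, under which $m$ is a static quantity. For the present dynamics we show that $m$ is strictly smaller than its static value at every slope, unless the potential is quadratic. The proof treats the dynamics as a variational scheme for a convex free energy. The decomposition of closed forms, which is the usual obstacle in the non-gradient method, is obtained from a Perron--Frobenius argument.
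\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A curved interface between two phases moves so as to lower its surface free energy. In 1993 Spohn \cite{Sp} turned this principle into a prediction for reversible stochastic dynamics of height functions over $\Z^d$. After diffusive rescaling, the height should solve
\begin{equation}\label{pde}
\partial_th=m(\nabla h)\,\dv\big(D\sigma(\nabla h)\big).
\end{equation}
This is the gradient flow of $\int\sigma(\nabla h)$ for the metric $\int\dot h^2/m(\nabla h)$. The surface tension $\sigma$ is an equilibrium quantity. The \emph{mobility} $m$ depends on the dynamics and should be given by a Green--Kubo formula, that is, a static term minus the time integral of an autocorrelation. The latter term is absent under the \emph{gradient condition}, which says that the total height has no drift in any configuration.

For $d\ge2$ the known derivations of \eqref{pde} concern dynamics satisfying this condition, notably the Langevin dynamics of Funaki--Spohn \cite{FS} and the lozenge dynamics of Laslier--Toninelli \cite{LT}; see the survey \cite{To}. To our knowledge it has remained open to derive \eqref{pde}, in some dimension $d\ge2$, for a dynamics whose Green--Kubo term does not vanish. Our main result (Theorem \ref{main}) does this in every dimension, for the heat-bath dynamics of the $\nabla\phi$ model with alternating updates.

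Our argument has features in common with the approach of Berman--\"Onnheim \cite{BO} to mean field limits. They obtain a macroscopic gradient flow from a variational time discretization, a static large $N$ limit, and convexity of the microscopic energy, without using any continuity of the drift. We consider a model with local interactions. The new difficulty is that the metric of the gradient flow is itself changed in the limit.

\subsection{Heat-bath dynamics and its hydrodynamic limit}

Let $d\ge2$, let $N$ be even and put $\T_N=(\Z/N\Z)^d$, $\T^d=(\R/\Z)^d$. The energy of a height function $\phi:\T_N\to\R$ is
\[
H(\phi)=\sum_x\sum_{i=1}^dV(\nabla_i\phi(x)),\qquad\nabla_i\phi(x)=\phi_{x+e_i}-\phi_x .
\]
Throughout the paper we make the following \emph{Main Assumptions}: $V\in C^2(\R)$, $V(-z)=V(z)$, $V(0)=0$, the function $V''$ is H\"older continuous, and
\[
0<c_-\le V''\le c_+<\infty .
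\]
A site is even or odd according to the parity of the sum of its coordinates, and we write $x\equiv0$ or $x\equiv1$. The \emph{heat-bath dynamics} $(\phi^n)_{n\ge0}$ is defined as follows. To pass from $\phi^n$ to $\phi^{n+1}$, resample independently every height $\phi_x$ with $x\equiv n$ from the probability density proportional to
\begin{equation}\label{kernel}
z\mapsto\exp\Big(-\sum_{y\sim x}V(z-\phi_y)\Big),
\end{equation}
where $y\sim x$ runs over the neighbors of $x$. Observed at every second step, the heights on one sublattice form a Markov chain which is reversible for the corresponding marginal of $e^{-H}d\phi$. The rescaled height is
\[
h_N(t,\zeta)=N^{-1}\phi^{\lfloor N^2t\rfloor}_{\lfloor N\zeta\rfloor},\qquad t\ge0,\ \zeta\in\T^d .
\]

To define the mobility, let $E_x$ be the operator which averages $\phi_x$ against \eqref{kernel}, and set
\[
P^j=\prod_{x\equiv j}E_x,\qquad\theta_x=\phi_x-E_x\phi_x .
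\]
A \emph{local function} is a function of finitely many height differences. It is \emph{even-measurable} if it involves only differences between even sites, and odd-measurable functions are defined similarly. Write $(\tau_zw)(\phi)=w(\phi_{z+\cdot})$, and let $\av{\cdot}_p$ be the expectation in the ergodic gradient Gibbs measure $\pi_p$ on $\Z^d$ of slope $p\in\R^d$ (see Section \ref{gibbs}). We define
\begin{equation}\label{mob}
m(p)=\inf_F\sum_{z\equiv0}\av{w_F\,\tau_zw_F}_p,\qquad w_F=\theta_0+F-P^0F,
\end{equation}
where $F$ ranges over the even-measurable local $C^1$ functions with bounded derivatives. The sum has only finitely many non-zero terms. This is the variational form of the Green--Kubo formula (see the appendix).

\begin{thm}\label{main}
Let $h_0\in C(\T^d)$ and suppose that the initial data, which may be deterministic, satisfy $\E\|h_N(0)-h_0\|_\infty^2\to0$. Then for every $T>0$
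\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \E\|h_N(t)-h(t)\|^2_{L^2(\T^d)}=0,
\]
where $h$ is the unique viscosity solution of \eqref{pde} with $h(0)=h_0$ and $m$ is given by \eqref{mob}.
\end{thm}

No smallness is required of $h_0$ or of $c_+/c_--1$, and the solution is not assumed to be smooth.

\subsubsection{Outline of the proof and comparison with earlier results}

Each step of the dynamics minimizes the free energy among all laws with a given marginal on one sublattice. This description of the Gibbs sampler is well known; see for instance \cite{ALZ}. It plays the role which the minimizing movement scheme has in \cite{BO}. Convexity of $H$ makes each step a contraction in the supremum norm, and this yields bounds which are uniform in $N$. A static argument then shows that the limiting distribution of local slopes is a Dirac mass. This corresponds to the step in \cite{BO} that goes back to Messer--Spohn \cite{MS}, although we carry it out with the energy identity of \cite{FS}.

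The evolution variational inequality behind \cite{BO} is not available here, and two further arguments replace it. The first shows that the limit is deterministic. It uses the averaging trick of Benjamini--Kalai--Schramm \cite{BKS}, which Chatterjee \cite{Ch} applied to monotone growth models. The second identifies the mobility, following the non-gradient method of Varadhan \cite{Va} and Quastel \cite{Qu}. That method requires a decomposition of closed forms, which is usually proved by spectral gap and boundary estimates for product or rapidly mixing measures \cite{KL}. The measures $\pi_p$ have slowly decaying correlations, and we argue differently. We show that the derivative of a harmonic form is an invariant density for a Markov operator, which describes the interface as seen from a random walk. Such densities are unique, by a positivity argument familiar from random walks in random environments \cite{Ko}. This is the main new step (Theorem \ref{closed}).

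The Funaki--Spohn theorem has been extended to boundary conditions \cite{Ni}, made quantitative \cite{AD}, and proved for degenerate convex potentials \cite{Da}. In all these cases $m\equiv1$. In \cite{LT} the mobility is not constant, but it is static. Heat-bath dynamics has been analyzed for $d=1$ \cite{CLL} and for quadratic $V$ \cite{GG}. In both cases $E_x\phi_x$ is the average of the neighboring heights, so the gradient condition holds.

\subsection{The Green--Kubo term}

Taking $F=0$ in \eqref{mob} gives the static term $\av{\theta_0^2}_p$. Our second result shows that the dynamical correction is always present outside the Gaussian case.

\begin{thm}\label{second}
The function $m$ is continuous and
\[
\frac1{2dc_+}\le m(p)\le\av{\theta_0^2}_p\le\frac1{2dc_-}.
\]
If $V$ is not quadratic, then $m(p)<\av{\theta_0^2}_p$ for every $p\in\R^d$.
\end{thm}

\subsection{Organization}

Section \ref{setup} contains the general setup, the static limit and the a priori estimates. In Section \ref{mobility} we study the mobility and prove both theorems. Section \ref{outlook} discusses dynamics which our proof does not cover. The appendix explains formally why \eqref{mob} is a Green--Kubo formula.

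\section{General setup and a priori estimates}\label{setup}

\subsection{Notation}

We write $\partial_x=\partial/\partial\phi_x$, $\bar\phi=N^{-d}\sum_x\phi_x$, and $\Ent(\cdot|\cdot)$ for relative entropy. Constants $C$ never depend on $N$. Put
\[
\partial_x^*b=b\,\partial_xH-\partial_xb,\qquad s_{xy}=V'(\phi_x-\phi_y)-E_xV'(\phi_x-\phi_y)\quad(y\sim x).
\]
Thus $\partial_x^*$ is the adjoint of $\partial_x$ for the density \eqref{kernel}, and $E_x\partial_x^*b=0$.

The density \eqref{kernel} is uniformly log-concave. Under it, $\theta_x$ therefore has variance at most $1/(2dc_-)$ and Gaussian tails, uniformly in the neighboring heights. Under $P^j$ the heights of parity $j$ are independent. Hence $P^j$ satisfies the logarithmic Sobolev inequality and Talagrand's quadratic transport inequality, with constants independent of $N$ \cite{BGL}.

\subsection{Gibbs measures and the surface tension}\label{gibbs}

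A gradient Gibbs measure is a law of height differences on $\Z^d$ which is invariant under every $E_x$. Under such a measure, $P^0$ and $P^1$ are the conditional expectations onto the odd-measurable and the even-measurable functions, respectively. We use the following known results.

\begin{itemize}
\item[(G1)] For each $p$ there is exactly one translation-ergodic gradient Gibbs measure $\pi_p$ with finite second moments and $\av{\nabla\phi(0)}_p=p$. It is a weak limit of Gibbs measures on tori with tilt $p$ \cite{FS}.
\item[(G2)] The surface tension $\sigma$ satisfies \cite{FS}
\[
\av{V'(\nabla_i\phi(0))}_p=\partial_i\sigma(p),\qquad\sum_i\av{\nabla_i\phi(0)V'(\nabla_i\phi(0))}_p=p\cdot D\sigma(p)+1 .
\]
\item[(G3)] We have $\sigma\in C^2(\R^d)$ \cite{AW} and $C^{-1}I\le D^2\sigma\le CI$ \cite{DGI,GOS}.
\end{itemize}

By (G1), every translation invariant gradient Gibbs measure with finite second moments is a mixture of the $\pi_p$. The Brascamp--Lieb inequality on the torus passes to the limit and gives $\Var_{\pi_p}(\sum_{z\in\Lambda}\tau_zw)\le C_w|\Lambda|$, uniformly in $p$, for bounded local $C^1$ functions $w$ with bounded derivatives. Consequently $\pi_p$ is ergodic under the even translations. The same bound holds for any weak limit of measures $\pi_{p_k}$ with $p_k\to p$. Such a limit is therefore ergodic, so $p\mapsto\pi_p$ is weakly continuous by (G1).

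\subsection{Convexity and contraction}

For $a\in\R$ multiply \eqref{kernel} by $e^{az}$ and normalize. Let $Z\mapsto Q_x(Z;\phi,a)$ be the increasing map which sends the standard Gaussian law to the resulting density.

\begin{lem}\label{one}
We have $0<\partial_ZQ_x\le C$ and $0\le\partial_aQ_x\le C$. The derivatives $\partial_yQ_x$, $y\sim x$, are positive and sum to $1$. Moreover, there are continuous local functions $\alpha_{xy}>0$, of class $C^1$ in $\phi_x$, with $\sum_{y\sim x}\alpha_{xy}=1$ and $\partial_x^*\alpha_{xy}=s_{xy}$. For $C^1$ functions $g$ with bounded derivatives and $y\sim x$,
\begin{equation}\label{inter}
\partial_yE_xg=E_x[\partial_yg+s_{xy}g]=E_x[\partial_yg+\alpha_{xy}\partial_xg].
\end{equation}
\end{lem}

\begin{proof}
Let $\rho$ be the density. For $u$ with $\int u\rho=0$, put $\Theta[u](z)=\rho(z)^{-1}\int_z^\infty u\rho$. Then $\Theta[-\rho'/\rho]=1$. Also $\Theta[u]\ge0$ if $u$ is non-decreasing, with strict inequality if $u$ is strictly increasing. If $\rho$ depends on a parameter $\lambda$ and $\partial_\lambda\log\rho=u$, then differentiating $\int_{-\infty}^{Q_x}\rho$ gives $\partial_\lambda Q_x=\Theta[u](Q_x)$.

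For $\lambda=\phi_y$ the function $u$ is $V'(z-\phi_y)$ minus its mean. These functions are strictly increasing and sum to $-\rho'/\rho$. For $\lambda=a$ the function $u$ is $z$ minus its mean, and $-\rho'/\rho-2dc_-u$ is non-decreasing. This proves the claims on $\partial_yQ_x$ and $\partial_aQ_x$. The bound on $\partial_ZQ_x$ is Caffarelli's contraction theorem in dimension one \cite{BGL}. Finally, take $a=0$ and $\alpha_{xy}=\Theta[s_{xy}](\phi_x)$. Then \eqref{inter} follows from $\partial_y\rho=s_{xy}\rho$ and an integration by parts.
\end{proof}

We realize the dynamics as $\phi^{n+1}_x=Q_x(Z_{x,n};\phi^n,0)$ for $x\equiv n$, with independent standard Gaussian variables $Z_{x,n}$. Each step commutes with the addition of constants, and its Jacobian is a stochastic matrix. Hence, for two solutions $\phi,\phi'$ driven by the same variables, and for each $k$,
\begin{equation}\label{contr}
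\|\phi^n-\phi'^n\|_\infty\le\|\phi^0-\phi'^0\|_\infty,\qquad\sum_y\Big|\frac{\partial\phi^n_x}{\partial Z_{y,k}}\Big|\le C .
\end{equation}

\subsection{The variational scheme and the static limit}

The free energy of a probability density $\mu$ on $\R^{\T_N}$ is $\mathcal F(\mu)=\int H\mu+\int\mu\log\mu$. By the chain rule for entropy,
\begin{equation}\label{scheme}
\mathcal F(\mu)-\mathcal F(\mu P^j)=I^j(\mu):=\Ent(\mu\,|\,\mu P^j).
\end{equation}
Thus $\mu P^j$ minimizes $\mathcal F$ among the laws which agree with $\mu$ on the other sublattice. The next result identifies the limit of laws that are almost fixed by both minimizations.

\begin{prop}\label{static}
Let $\phi$ have law $\nu_N$, where $N\to\infty$ along some sequence. Assume that
\[
\E H\le CN^d,\qquad I^0(\nu_N)+I^1(\nu_N)\le CN^{d-2},\qquad\E\|N^{-1}\phi_{\lfloor N\cdot\rfloor}-g\|_{L^2}^2\to0
\]
for a deterministic function $g$. Then $g\in H^1(\T^d)$. For $j\in\{0,1\}$, $G\in C(\T^d)$ and any continuous local $w$ of at most linear growth,
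\[
2N^{-d}\sum_{x\equiv j}G(x/N)\,\E\tau_xw\to\int G\,\av{w}_{\nabla g}\,d\zeta .
\]
\end{prop}

\begin{proof}
The energy bound gives $g\in H^1$. By the transport inequality we can couple $\phi$ with $\phi^{(j)}$, of law $\nu_NP^j$, so that the two agree off the sites of parity $j$ and
\begin{equation}\label{couple}
\E\sum_x|\phi_x-\phi^{(j)}_x|^2\le CN^{d-2}.
\end{equation}

\emph{Step 1.} The measures $N^{-d}\sum_x\delta_{x/N}\otimes\mathrm{Law}(\nabla\phi(x+\cdot))$ are tight. Let $d\zeta\otimes Y_\zeta$ be a limit point. For a.e.\ $\zeta$ the measure $Y_\zeta$ is translation invariant and has finite second moments. If $w$ is local, bounded and $C^1$ with bounded derivatives, then $w-E_0w$ is Lipschitz, and its translate by $x\equiv j$ has mean zero under $\nu_NP^j$. So \eqref{couple} shows that $Y_\zeta$ is a Gibbs measure, and $Y_\zeta=\int\pi_p\,\lambda_\zeta(dp)$ for some $\lambda_\zeta$. Functions of linear growth are uniformly integrable by the energy bound. In particular, summation by parts gives $\int p\,\lambda_\zeta(dp)=\nabla g(\zeta)$.

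\emph{Step 2.} Let $\chi$ be smooth and $c_x=N\chi(x/N)$. For $x\equiv j$, integration by parts gives
\[
\E\big[(\phi_x^{(j)}-c_x)\,\partial_xH(\phi^{(j)})\big]=1,\qquad\E|\partial_xH(\phi^{(j)})|^2\le2dc_+ .
\]
The function $\partial_xH$ is Lipschitz in $\phi_x$ and involves no other height of parity $j$. Hence \eqref{couple} and the Cauchy--Schwarz inequality give
\begin{align*}
\Big|\sum_x\E[(\phi_x-c_x)\partial_xH]-N^d\Big|&\le CN^{d/2-1}\Big(\big(\E\textstyle\sum_x|\phi_x-c_x|^2\big)^{1/2}+N^{d/2}\Big)\\
&\le CN^d\big(\|g-\chi\|_{L^2}+o(1)\big).
\end{align*}
Sum by parts on the left. Apply Fatou's lemma to $zV'(z)\ge0$ and use (G2) to get
\[
\iint(p-\nabla\chi)\cdot D\sigma(p)\,\lambda_\zeta(dp)\,d\zeta\le C\|g-\chi\|_{L^2}.
\]
Let $\chi\to g$ in $H^1$. Since $\lambda_\zeta$ has mean $\nabla g(\zeta)$, we obtain
\[
\iint(p-\nabla g)\cdot(D\sigma(p)-D\sigma(\nabla g))\,\lambda_\zeta(dp)\,d\zeta\le0 .
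\]
By (G3), $\lambda_\zeta$ is the Dirac mass at $\nabla g(\zeta)$.

\emph{Step 3.} If we average only over $x\equiv j$, any limit point at $\zeta$ is invariant under even translations and is bounded by $2\pi_{\nabla g(\zeta)}$. By ergodicity it equals $\pi_{\nabla g(\zeta)}$.
\end{proof}

\subsection{Well-prepared initial data}

For $a\in\R^{\T_N}$ with $\sum a_x=0$, let $\nu^a$ be the probability measure with density proportional to
\[
\exp\Big(-H(\phi)+\sum_xa_x\phi_x-\bar\phi^2/2\Big).
\]
Under $\nu^a$ the variable $\bar\phi$ is standard Gaussian and independent of the height differences. Comparison with Gaussian integrals gives $\int e^{H/2}d\nu^0\le C^{N^d}$. Thus for every $\mu$
\begin{equation}\label{energy}
\int H\,d\mu\le2\Ent(\mu|\nu^0)+CN^d .
\end{equation}
Now fix a smooth function $\psi$ on $\T^d$ with mean zero. The function $f=-\dv D\sigma(\nabla\psi)$ is continuous. From here on we take
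\[
a_x=N^{-1}\Big(f(x/N)-N^{-d}\sum_yf(y/N)\Big).
\]

\begin{prop}\label{prepared}
We have $\Ent(\nu^a|\nu^0)\le CN^d$, and under $\nu^a$
\[
\E\max_x|N^{-1}\phi_x-\psi(x/N)|^2\to0 .
\]
\end{prop}

\begin{proof}
Let $u^b_x=\int\phi_x\,d\nu^b$, so that $u^0=0$. We claim that
\begin{equation}\label{nash}
\|u^b-u^{b'}\|_\infty\le CN^2\|b-b'\|_\infty .
\end{equation}
Run the Langevin dynamics of $H-\sum b_x\phi_x$ and of $H-\sum b'_x\phi_x$ on $\{\bar\phi=0\}$, with the same noise and the same initial point. The difference solves a discrete equation $\partial_tv=\dv(A\nabla v)+b-b'$, with time-dependent conductances $A\in[c_-,c_+]$. The propagator of this equation contracts $\ell^\infty$. By Nash's inequality and the spectral gap of the torus, its $\ell^\infty$ norm on functions of mean zero over a time $t$ is at most $Ce^{-t/(CN^2)}$. Duhamel's formula and $t\to\infty$ give \eqref{nash}.

Applying \eqref{nash} to $a$, $0$ and the translates of $a$ shows that the functions $x/N\mapsto u^a_x/N$ are bounded and equicontinuous. In particular
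\[
\Ent(\nu^a|\nu^0)\le\Ent(\nu^a|\nu^0)+\Ent(\nu^0|\nu^a)=\sum_xa_xu^a_x\le CN^d .
\]
By the Brascamp--Lieb inequality, applied to the tilted measures, $\phi_x-u^a_x$ is sub-Gaussian with variance parameter at most $C\log N$. So $\E\max_x|\phi_x-u_x^a|^2\le C\log^2N$.

It remains to show that any uniform limit $g$ of $u^a/N$ equals $\psi$. The logarithmic Sobolev inequality gives
\[
I^j(\nu^a)\le C\sum_x\E|a_x-N^{-d}\bar\phi|^2\le CN^{d-2}.
\]
In view of \eqref{energy}, Proposition \ref{static} applies. Multiply the identity $\E\partial_xH=a_x$ by a smooth test function, sum by parts and use (G2). This gives $-\dv D\sigma(\nabla g)=f$. Since $\int g=0$, it follows from (G3) that $g=\psi$.
\end{proof}

\subsection{Estimates uniform in $N$}

For the rest of this section $T$ is fixed and $\phi^0$ has law $\nu^a$. Let $\mu_n$ be the law of $\phi^n$, and let $I_n=I^j(\mu_n)$ with $j\equiv n$.

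\begin{prop}\label{apriori}
For $n\le TN^2$ and all $x$,
\begin{itemize}
\item[(i)] $\E(\phi^n_x)^2\le CN^2$;
\item[(ii)] $\E H(\phi^n)+\sum_{k\le n}I_k\le CN^d$;
\item[(iii)] $|\E\phi^{n+2}_x-\E\phi^n_x|\le C/N$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iv)] $\sup_{t\le T}\E\|h_N(t)-\E h_N(t)\|_{L^2}^2\to0$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The solution started from $0$ has mean zero by symmetry. Its variance is at most $Cn$, by \eqref{contr} and the Gaussian Poincar\'e inequality. Compare $\phi^n$ with this solution, using \eqref{contr} and Proposition \ref{prepared}.

(ii) Up to a constant, $\Ent(\mu|\nu^0)$ equals $\mathcal F(\mu)+\frac12\int\bar\phi^2d\mu$. Hence \eqref{scheme} gives
\[
\Ent(\mu_n|\nu^0)+\sum_{k<n}I_k\le\Ent(\mu_0|\nu^0)+\tfrac12\E(\bar\phi^n)^2\le CN^d .
\]
Now apply \eqref{energy}.

(iii) Let $\tilde\phi^k$ be the dynamics defined with $Q_x(\cdot\,;\cdot,a_x)$, with the same initial point and the same Gaussian variables. Lemma \ref{one} gives $\|\phi^2-\tilde\phi^2\|_\infty\le C/N$. The law of the height differences of $\tilde\phi^k$ does not depend on $k$. The conditional mean of an increment of $\tilde\phi_x$ is a function of these differences, and it has expectation zero under $\nu^a$. So $\E\tilde\phi^2=\E\phi^0$.

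Put $\Gamma(\varphi)=\E[\phi^n_x\,|\,\phi^0=\varphi]$. Since $\Gamma(\varphi)-\bar\varphi$ depends only on height differences, $\E\Gamma(\tilde\phi^2)=\E\Gamma(\phi^0)$. Since $\Gamma$ is $1$-Lipschitz for $\|\cdot\|_\infty$,
\[
|\E\phi_x^{n+2}-\E\phi^n_x|=|\E\Gamma(\phi^2)-\E\Gamma(\tilde\phi^2)|\le C/N .
\]

(iv) By (ii), mollifying $h_N(t)$ at scale $\delta$ changes it by $O(\delta+1/N)$ in mean square. It therefore suffices to show that
\[
X=N^{-d}\sum_xG(x/N)\phi^n_x
\]
has variance $o(N^2)$, uniformly in $n\le TN^2$ and in $G$ with bounded Lipschitz norm. By \eqref{contr} and Proposition \ref{prepared}, we may replace the initial data by $N\psi(\cdot/N)$.

Let $B$ be the set of even sites in a cube of side $\lceil\sqrt N\,\rceil$ at the origin. For $z\in B$ define $X_z$ in the same way as $X$, with the same Gaussian variables, but with $G$ and $\psi$ translated by $z/N$. Then $\E|X_z-X|^2\le C|z|^2\le CN$, by \eqref{contr} and (i). Let $\hat X$ be the average of the $X_z$, and write $D_{y,k}=\partial/\partial Z_{y,k}$. By \eqref{contr} we have $\sum_y|D_{y,k}\hat X|\le C$. Also, $X_z$ is obtained from $X$ by translating the Gaussian variables, so
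\[
\E|D_{y,k}\hat X|\le|B|^{-1}\sum_{z\in B}\E|D_{y-z,k}X|\le C/|B| .
\]
Therefore
\[
\sum_{y,k}\|D_{y,k}\hat X\|_2^2\le Cn,\qquad\sum_{y,k}\|D_{y,k}\hat X\|_1^2\le Cn/|B| .
\]
Talagrand's inequality for the Gaussian measure \cite{CL} states that
\[
\Var\hat X\le C\sum_{y,k}\frac{\|D_{y,k}\hat X\|_2^2}{1+\log(\|D_{y,k}\hat X\|_2/\|D_{y,k}\hat X\|_1)} .
\]
Split the sum according to whether the ratio of the two norms exceeds $N^{1/8}$. This gives $\Var\hat X\le Cn/\log N+CnN^{1/4}/|B|=o(N^2)$.
\end{proof}

By (ii) and (iii), the Arzel\`a--Ascoli theorem applies to $\E h_N$. Using (iv), we may pass to a subsequence along which
\begin{equation}\label{limit}
\sup_{t\le T}\E\|h_N(t)-h(t)\|_{L^2}^2\to0,
\end{equation}
where $h$ is deterministic, $h(0)=\psi$, $\sup_t\|h(t)\|_{H^1}\le C$ and $|\partial_th|\le C$. We fix such a subsequence.

For even $n\ge2$ we have $\mu_nP^1=\mu_n$, so $I^1(\mu_n)=0$. By (ii), the times $t=n/N^2$ with $I_n>LN^{d-2}$ occupy a set of measure at most $C/L$. Apply Proposition \ref{static} at the remaining times, use dominated convergence, and let $L\to\infty$. For continuous $G$, and for $w$ and $j$ as in that proposition, this gives
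\begin{equation}\label{le}
4N^{-d-2}\sum_{\substack{n\text{ even}\\ n\le TN^2}}\sum_{x\equiv j}G\Big(\frac n{N^2},\frac xN\Big)\E\tau_xw(\phi^n)\to\int_0^T\!\!\int G\,\av{w}_{\nabla h}.
\end{equation}

\subsection{Currents}

Let $\cN$ be the space of continuous local functions $w$ such that $P^0w=0$ and $|w|\le C(1+\sum_{x\in\Lambda}|\theta_x|)$ for some finite set $\Lambda$ of even sites. It contains $\theta_0$, $\partial_0H$ and the following two subspaces, neither of which depends on a slope.
\begin{itemize}
\item The space $\cE$ of \emph{exact forms} $F-P^0F$, with $F$ as in \eqref{mob}.
\item The space $\cC$ of \emph{cycles}, that is, of $\gamma\in\cN$ with $P^1\gamma=0$.
\end{itemize}
For local functions $w,w'\in L^2(\pi_p)$ annihilated by $P^0$, put
\[
\ip w{w'}_p=\sum_{z\equiv0}\av{w\,\tau_zw'}_p,\qquad\nn w_p^2=\ip ww_p .
\]
By conditional independence, a term vanishes unless $w$ and $\tau_zw'$ involve a common even site. The form is non-negative, since it is a limit of normalized variances. For $w,w'\in\cN$ it is the $\pi_p$-mean of the bounded continuous local function $\sum_zP^0[w\tau_zw']$. It is then bounded and continuous in $p$.

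For $G\in C_c^\infty((0,T)\times\T^d)$ and $w\in\cN$, define
\[
J_N(G,w)=2N^{-d-1}\sum_{n\text{ even}}\sum_{x\equiv0}G\Big(\frac n{N^2},\frac xN\Big)\E\tau_xw(\phi^n).
\]

\begin{lem}\label{currents}
We have $J_N(G,w)\to0$ for $w\in\cE+\cC$, and
\[
J_N(G,\theta_0)\to-\iint G\,\partial_th,\qquad J_N(G,\partial_0H)\to\iint\nabla G\cdot D\sigma(\nabla h).
\]
\end{lem}

\begin{proof}
Let $n\ge2$ and $x$ be even. Cycles have mean zero because $\mu_nP^1=\mu_n$. Next,
\[
\E\tau_x(F-P^0F)(\phi^n)=\E\tau_xF(\phi^n)-\E\tau_xF(\phi^{n+2}).
\]
Summation by parts in $n$ and the energy bound give $J_N(G,F-P^0F)=O(1/N)$. In the same way $\E\theta_x(\phi^n)=\E\phi^n_x-\E\phi^{n+2}_x$, and \eqref{limit} gives the limit for $\theta_0$. Here the energy bound allows us to replace the average over even sites by the average over all sites. Finally, $\E\partial_yH(\phi^n)=0$ for odd $y$. So in $J_N(G,\partial_0H)$ we may sum over all sites, sum by parts in space, and apply \eqref{le} and (G2).
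\end{proof}

\begin{prop}\label{fluct}
For any $r_1,\dots,r_k\in\cN$ and $G_1,\dots,G_k\in C_c^\infty((0,T)\times\T^d)$,
\[
\limsup_N\Big|\sum_iJ_N(G_i,r_i)\Big|\le C\Big(\iint\nn{\textstyle\sum_iG_ir_i}^2_{\nabla h}\Big)^{1/2},
\]
where $C$ does not depend on $k$, the $r_i$ or the $G_i$.
\end{prop}

\begin{proof}
Fix $\lambda>0$ and put $R_n=\sum_{x\equiv0}\sum_iG_i(n/N^2,x/N)\tau_xr_i$. The entropy inequality, applied conditionally on the odd heights, gives for even $n$
\[
\E R_n(\phi^n)\le\frac N\lambda\Big(I_n+\E\log P^0e^{\lambda R_n/N}\Big).
\]
Partition $\T_N$ into boxes $B$ with sides between $\ell$ and $2\ell$, where $\ell$ is large, and let $R_{n,B}$ be the part of $R_n$ with $x\in B$. Color the boxes with $3^d$ colors so that boxes of the same color do not touch. The corresponding $R_{n,B}$ are then independent under $P^0$. They are centered, and they have Gaussian tails uniformly in the odd heights. H\"older's inequality and a Taylor expansion give
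\begin{align*}
\log P^0e^{\lambda R_n/N}&\le3^{-d}\sum_B\log P^0e^{3^d\lambda R_{n,B}/N}\\
&\le\frac{3^d\lambda^2}{2N^2}\sum_BP^0R_{n,B}^2+O(N^{d-3}).
\end{align*}
Set $v_{ii'}=\sum_{z\equiv0}P^0[r_i\tau_zr_{i'}]$. Then
\[
\sum_BP^0R_{n,B}^2=\sum_{x\equiv0}\sum_{i,i'}(G_iG_{i'})\Big(\frac n{N^2},\frac xN\Big)\tau_xv_{ii'}+O(N^d/\ell).
\]
Sum over $n$, and use Proposition \ref{apriori}(ii) and \eqref{le}. Letting $N\to\infty$ and then $\ell\to\infty$, we get
\[
\limsup_N\sum_iJ_N(G_i,r_i)\le\frac C\lambda+\frac{3^d\lambda}4\iint\nn{\textstyle\sum_iG_ir_i}^2_{\nabla h}.
\]
Optimize in $\lambda$, and repeat the argument with $-G_i$.
\end{proof}

\section{The mobility and proofs of the main results}\label{mobility}

\subsection{Setup}

Fix $p$ and omit it from the notation. Let $\cH$ be the Hilbert space obtained by completing the local $L^2(\pi_p)$ functions annihilated by $P^0$, modulo null elements, for $\nn\cdot$. Even translations act trivially on $\cH$. On functions of a fixed finite set of heights, $\nn\cdot$ is bounded by a multiple of the $L^2$ norm.

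\begin{lem}\label{orth}
We have $\cE\perp\cC$, $\cE\perp\partial_0H$, $\theta_0\perp\cC$ and $\ip{\theta_0}{\partial_0H}=1$.
\end{lem}

\begin{proof}
Let $\gamma\in\cC$ and $z\equiv0$. Then $\av{\gamma\,\tau_z(F-P^0F)}=\av{\gamma\,\tau_zF}=0$, because $P^0\gamma=P^1\gamma=0$. Next, $\ip{F-P^0F}{\partial_0H}=\sum_{z\equiv0}\av{\partial_zF}=0$, since $F$ is unchanged when a constant is added to all even heights.

The function $\theta_z-(\phi_z-\phi_{e_1})$ is odd-measurable, so $\av{\theta_z\gamma}=\av{(\phi_z-\phi_{e_1})\gamma}$. The right side does not depend on the even site $z$, because $P^1\gamma=0$. The left side vanishes for large $|z|$. Hence it vanishes for all even $z$. The last identity is an integration by parts.
\end{proof}

Let $\xi_p$ be the orthogonal projection of $\theta_0$ onto $\cE^\perp$. By \eqref{mob} and Lemma \ref{orth},
\begin{equation}\label{xi}
m(p)=\nn{\xi_p}^2=\ip{\xi_p}{\theta_0},\qquad\ip{\xi_p}{\partial_0H}=1,\qquad\xi_p\perp\cE+\cC .
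\end{equation}
We call the elements of $(\cE+\cC)^\perp$ \emph{harmonic}. We will show that they are all multiples of $\xi_p$.

\subsection{The interface seen from a random walk}

On the even-measurable functions in $L^2(\pi_p)$, define
\[
Sw=\sum_{y\sim0}\tau_{-y}P^0[\alpha_{y0}w].
\]
This operator is bounded and preserves positivity. Since $\tau_{-y}P^0=P^1\tau_{-y}$ for odd $y$, we have $S1=\sum_yP^1\alpha_{0,-y}=1$, and
\begin{equation}\label{Stwo}
S^2w=\sum_{y\sim0}\sum_{x\sim y}\tau_{-x}P^1[\alpha_{xy}w_y],\qquad w_y:=P^0[\alpha_{y0}w].
\end{equation}
Let $S^*$ be the adjoint of $S$.

\begin{lem}\label{PF}
If $K\in L^2(\pi_p)$ is even-measurable, $S^{*2}K=K$ and $\av K=0$, then $K=0$.
\end{lem}

\begin{proof}
By positivity, $S^{*2}K^+\ge K^+$. Both sides have the same mean, so they are equal. With $A=\{K>0\}$ this gives $\av{K^+S^21_{A^c}}=\av{K^+1_{A^c}}=0$. All the $\alpha_{xy}$ are strictly positive. So \eqref{Stwo} implies
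\[
\av{1_A\,\tau_{-x}P^1P^01_{A^c}}=0\qquad\text{whenever }x\sim y\sim0\text{ for some }y.
\]
For $x=0$ this says that $\av{P^01_A\cdot P^01_{A^c}}=0$. Thus $P^01_A$ takes only the values $0$ and $1$, and hence equals $1_A$. It follows that $P^1P^01_{A^c}=1_{A^c}$. The other values of $x$ now show that $A$ is invariant under even translations. By ergodicity $K$ has constant sign, so $K=0$.
\end{proof}

\subsection{Harmonic forms}

Call a local function $b$ \emph{admissible} if it is bounded and continuous, $\partial_0b$ is continuous, and $\partial_0^*b\in L^2(\pi_p)$. Cutting off and mollifying, we find $C_c^\infty$ functions $b_k$ of a fixed finite set of differences such that $b_k\to b$ and $\partial_0^*b_k\to\partial_0^*b$ in $L^2$. They can be taken even-measurable if $b$ is.

\begin{lem}\label{harm}
If $\xi\in\cH$ is harmonic, there is an even-measurable $K\in L^2(\pi_p)$ with $S^{*2}K=K$ such that
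\begin{equation}\label{K}
\ip\xi{\partial_0^*b}=\av{Kb}\qquad\text{for all admissible }b .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $w$ be a $C_c^\infty$ function of the differences between the heights in a finite set of even sites. Assume that this set contains all even sites within distance $2$ of the origin. Then
\[
F=P^1\partial_0^*w=w\,P^1\partial_0H-\partial_0w
\]
is even-measurable and $C^1$ with bounded derivatives. We claim that
\begin{equation}\label{key}
P^1P^0F=\sum_{y\sim0}\sum_{x\sim y}P^1[s_{xy}w_y],
\end{equation}
with $w_y$ as in \eqref{Stwo}. Let $g$ be an even-measurable $C_c^\infty$ local function. By \eqref{inter},
\[
\partial_0P^1P^0g=\sum_{y\sim0}P^1[\alpha_{y0}\,\partial_yP^0g],\qquad\partial_yP^0g=\sum_{x\sim y}P^0[s_{xy}g].
\]
Since $w$ is even-measurable, while $\partial_yP^0g$ and $w_y$ are odd-measurable, we get
\[
\av{g\,P^0F}=\av{w\,\partial_0P^1P^0g}=\sum_y\av{w_y\,\partial_yP^0g}=\sum_{y,x}\av{g\,s_{xy}w_y}.
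\]
This proves \eqref{key} almost everywhere. It then holds everywhere, since both sides are continuous and local.

By \eqref{key}, the function
\[
\partial_0^*w-(F-P^0F)-\sum_{y,x}s_{xy}w_y
\]
is annihilated by $P^1$. Each of its terms lies in $\cN$, so it is a cycle. As $\xi$ is harmonic,
\begin{equation}\label{key2}
\ip\xi{\partial_0^*w}=\sum_{y\sim0}\sum_{x\sim y}\ip\xi{s_{xy}w_y}.
\end{equation}

\emph{Step 2.} The function $s_{xy}w_y$ involves only one even site, namely $x$. Hence
\[
\nn{s_{xy}w_y}^2=\av{s_{xy}^2w_y^2}\le C\av{w^2}.
\]
By approximation, \eqref{key2} holds for all even-measurable admissible $w$, and its right side is continuous in $w\in L^2$. So there is an even-measurable $K\in L^2$ such that \eqref{K} holds for these $w$.

Now let $b$ be any $C_c^\infty$ local function. Then $P^1b$ is admissible and $\partial_0^*(b-P^1b)\in\cN$. The latter function is a cycle, because $\av{\partial_0g\,(b-P^1b)}=0$ for every even-measurable test function $g$. Therefore $\ip\xi{\partial_0^*b}=\av{KP^1b}=\av{Kb}$. By approximation, \eqref{K} holds for all admissible $b$.

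\emph{Step 3.} Since $w_y$ does not depend on $\phi_x$, Lemma \ref{one} gives $s_{xy}w_y=\partial_x^*(\alpha_{xy}w_y)$. The function $\tau_{-x}(\alpha_{xy}w_y)$ is admissible, and $x$ is even. Thus \eqref{key2}, \eqref{K} and \eqref{Stwo} yield
\[
\av{Kw}=\sum_{y,x}\av{K\,\tau_{-x}(\alpha_{xy}w_y)}=\av{K\,S^2w}
\]
for a dense set of even-measurable $w$. This means that $S^{*2}K=K$.
\end{proof}

\begin{thm}\label{closed}
For every $p$, the subspace $\cE+\cC+\R\,\partial_0H$ is dense in $\cH$.
\end{thm}

\begin{proof}
Let $\xi$ be orthogonal to this subspace, and let $K$ be given by Lemma \ref{harm}. Taking $b=1$ in \eqref{K} gives $\av K=\ip\xi{\partial_0H}=0$. So $K=0$ by Lemma \ref{PF}. Hence $\xi\perp\partial_x^*b$ for all even $x$ and all $C_c^\infty$ local functions $b$.

It remains to check that these functions span a dense subspace. Let $w$ be local with $P^0w=0$, and let $x_1,\dots,x_k$ be the even sites which it involves. Then
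\[
w=\sum_iE_{x_1}\cdots E_{x_{i-1}}(1-E_{x_i})w,
\]
and the $i$th term is annihilated by $E_{x_i}$. Consider the $L^2$ functions of the differences in a fixed finite set containing a site $x$ and its neighbors. Such a function is orthogonal to all $\partial_x^*b$ exactly when it does not depend on $\phi_x$. So the $\partial_x^*b$ are dense in the kernel of $E_x$, in $L^2$ and hence for $\nn\cdot$.
\end{proof}

\begin{cor}\label{decomp}
For each $p\in\R^d$ and $\epsilon>0$ there are $r\in\cN$ and a neighborhood $U$ of $p$ such that
\[
\theta_0-m(p)\,\partial_0H-r\in\cE+\cC,
\]
and such that $\nn r_{p'}<\epsilon$ and $|m(p')-m(p)|\le C\epsilon$ for all $p'\in U$. The constant $C$ depends only on $d$ and $c_-$.
\end{cor}

\begin{proof}
Suppose that $\theta_0-c\,\partial_0H-r\in\cE+\cC$ for some $c\in\R$. Pairing with $\xi_{p'}$ and using \eqref{xi} gives, for every slope $p'$,
\begin{equation}\label{pair}
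|m(p')-c|\le m(p')^{1/2}\nn r_{p'}\le(2dc_-)^{-1/2}\nn r_{p'}.
\end{equation}
By Theorem \ref{closed} we can choose $c$ and $r$ with $\nn r_p$ arbitrarily small. By \eqref{pair} with $p'=p$, we may then replace $c$ by $m(p)$ and absorb the difference into $r$. Now use the continuity of $p'\mapsto\nn r_{p'}$ and apply \eqref{pair} again.
\end{proof}

\subsection{Proof of Theorem \ref{second}}

Continuity follows from Corollary \ref{decomp}. The upper bounds follow by taking $F=0$. For the lower bound, \eqref{xi} gives
\[
1\le m(p)\,\nn{\partial_0H}^2=m(p)\av{\partial_0^2H}\le2dc_+\,m(p).
\]

Suppose that $m(p)=\av{\theta_0^2}_p$ for some $p$. Then $\xi_p=\theta_0$, so $\theta_0$ is harmonic. Since $\ip{\theta_0}{\partial_0^*b}=\av b$, the function $K$ of Lemma \ref{harm} equals $1$. Thus $S^{*2}1=1$. Applying Lemma \ref{PF} to $S^*1-1$ gives $S^*1=1$. By \eqref{inter}, this says that
\[
\sum_{y\sim0}\partial_0(E_y\phi_y)=\sum_{y\sim0}E_y\alpha_{y0}=1 .
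\]
By continuity the identity holds in every configuration.

Write $E_y\phi_y=M(z_1,\dots,z_{2d})$, where the $z_i$ are the neighboring heights. The function $M$ is $C^2$ and symmetric. Differentiate the identity with respect to $\phi_{2e_1}$. Only the term $y=e_1$ contributes, so one mixed second derivative of $M$ vanishes identically. By symmetry they all do. Since $M$ is odd and commutes with the addition of constants, it is the arithmetic mean.

Let $X_1,\dots,X_{2d}$ be independent, with density proportional to $e^{-V}$, and let $\bar X$ be their mean. A change of variables shows that
\[
M(z)=\bar z-\E\big[\bar X\,\big|\,X_i-\bar X=z_i-\bar z\text{ for all }i\big],
\]
where $\bar z$ is the mean of the $z_i$. So this conditional expectation vanishes. For centered samples of size at least $3$, this property characterizes the normal law, by the theorem of Kagan--Linnik--Rao \cite{KLR}. Since $2d\ge4$, the potential $V$ is quadratic. \qed

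\subsection{Conclusion of the proof of Theorem \ref{main}}

We first consider the well-prepared data, and let $h$ be a limit as in \eqref{limit}. Proposition \ref{fluct} with $r_1=\partial_0H$ and Lemma \ref{currents} show that the distribution
\[
q=\dv D\sigma(\nabla h)
\]
belongs to $L^2((0,T)\times\T^d)$.

\emph{The equation.} Fix $\epsilon,R>0$. By Corollary \ref{decomp}, the closed ball of radius $R$ in $\R^d$ has a finite Borel partition into sets $U_i$ with the following property. There are slopes $p_i$ and functions $r_i\in\cN$ such that $\theta_0-m(p_i)\partial_0H-r_i\in\cE+\cC$, and
\[
\nn{r_i}_p<\epsilon,\qquad|m(p)-m(p_i)|\le C\epsilon\qquad(p\in U_i).
\]
Lemma \ref{currents} and Proposition \ref{fluct} give
\[
\Big|\sum_i\iint G_i\big(\partial_th-m(p_i)q\big)\Big|\le C\Big(\iint\nn{\textstyle\sum_iG_ir_i}_{\nabla h}^2\Big)^{1/2}.
\]
Both sides are continuous in $G_i\in L^2$. We may therefore take $G_i=G\,1_{\{\nabla h\in U_i\}}$ for any $G\in L^2$. This yields
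\[
\Big|\iint_{\{|\nabla h|\le R\}}G\big(\partial_th-m(\nabla h)q\big)\Big|\le C\epsilon\,\|G\|_{L^2}(1+\|q\|_{L^2}).
\]
Letting $\epsilon\to0$ and then $R\to\infty$ shows that \eqref{pde} holds almost everywhere.

\emph{Uniqueness.} Since $|\partial_th|\le C$ and $m\ge1/(2dc_+)$, the function $q$ is bounded. For a.e.\ $t$ we have $h(t)\in H^2$, by difference quotients and (G3). Its derivatives solve
\[
\dv\big(D^2\sigma(\nabla h)\nabla\partial_kh\big)=\partial_kq .
\]
The De Giorgi--Nash theorem bounds $\nabla h(t)$ in a H\"older space, uniformly in $t$. The coefficients $D^2\sigma(\nabla h(t))$ thus have a uniform modulus of continuity. The Calder\'on--Zygmund estimates then bound $h(t)$ in $W^{2,s}$ for every $s<\infty$ \cite[Chapters 8 and 9]{GT}.

So $h$ is a Lipschitz function on $[0,T]\times\T^d$, with $\partial_th,D^2h\in L^s$ for all finite $s$, and it solves almost everywhere
\[
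\partial_th=m(\nabla h)\operatorname{tr}\big(D^2\sigma(\nabla h)D^2h\big).
\]
Such a strong solution is a viscosity solution, by the parabolic form of Bony's maximum principle \cite{CKS}. The right side is a continuous elliptic function of $(\nabla h,D^2h)$ alone, so the comparison principle holds \cite[Section 8]{CIL}. Hence $h$ is uniquely determined by $\psi$, and \eqref{limit} holds along the full sequence.

\emph{General initial data.} Adding a constant removes the restriction that $\psi$ has mean zero. Let $h_0$ be continuous, and choose smooth functions $\psi_k\to h_0$ uniformly. By comparison, the corresponding solutions $h^k$ converge uniformly. Their limit $h$ is the unique viscosity solution with initial value $h_0$.

Drive the given process and the well-prepared process $h_N^k$ for $\psi_k$ by the same Gaussian variables. By \eqref{contr} and Proposition \ref{prepared},
\[
\limsup_N\ \E\sup_t\|h_N(t)-h^k_N(t)\|_\infty^2\le C\|h_0-\psi_k\|_\infty^2 .
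\]
Letting $N\to\infty$ and then $k\to\infty$ concludes the proof. \qed

\section{Outlook}\label{outlook}

\subsection{Other update rules}

Theorem \ref{main} concerns alternating updates. We have not proved its analog for independent Poisson clocks at the sites. The main missing ingredient is Proposition \ref{apriori}(iv), whose proof uses that all the randomness is Gaussian. Without it we cannot exclude a random limit, and the bound on $\partial_th$ used for uniqueness would hold only for the mean.

\subsection{Other interfaces}

Lemma \ref{harm} differentiates in the heights, so it does not apply to discrete models such as the single-flip dynamics of lozenge tilings \cite{To}. For non-convex $V$ the equilibrium theory is still developing \cite{BCS}, and the weights $\alpha_{xy}$ can change sign. Both the contraction \eqref{contr} and the proof of Lemma \ref{PF} then break down.

\section{Appendix: The Green--Kubo formula}

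The following computation is formal and is not used above. The operator $P=P^1P^0$ is the two-step transition operator of the even heights. Put $\jmath=P^1\theta_0$, so that $-\jmath$ is the drift of $\phi_0$, and write $[F,F']=\sum_{z\equiv0}\mathrm{Cov}_{\pi_p}(F,\tau_zF')$. Expanding the square gives
\[
\nn{\theta_0+F-P^0F}_p^2=\av{\theta_0^2}_p+2[\jmath,F]+[F,(1-P)F].
\]
The minimum is attained at $F=-\sum_{k\ge0}P^k\jmath$, so that
\[
m(p)=\av{\theta_0^2}_p-\sum_{k\ge0}[\jmath,P^k\jmath].
\]
This is the discrete time form of the formula in \cite{Sp}. For $V(z)=z^2/2$ we have $\theta_0=\partial_0H/(2d)$. The correction then vanishes, and \eqref{pde} is the heat equation $\partial_th=\Delta h/(2d)$.

\end{document}
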